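# The limiting eigenvalue distribution of every polynomial in random permutation matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the empirical eigenvalue distribution of any noncommutative polynomial in independent uniform or Ewens permutation matrices and their inverses converges to the Brown measure of the same polynomial in free Haar unitaries. Matrix coefficients are allowed. The main step is a polynomial lower bound for the least singular value. It rests on a rigidity theorem: apart from explicit degenerate cases, solutions of local linear equations on a random graph cannot concentrate near an algebraic hypersurface.

## 1. Introduction

Fix $d\ge2$ and $\theta>0$. Let $\sigma=(\sigma_1,\dots,\sigma_d)$ be independent permutations of $[n]$ with the Ewens law, which gives a permutation weight proportional to $\theta^{\#\text{cycles}}$. The uniform law is the case $\theta=1$. Let $P=(P_1,\dots,P_d)$ be the permutation matrices, $(P_if)(x)=f(\sigma_ix)$.

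The eigenvalues of one permutation matrix can be read off from its cycles. Najnudel and Nikeghbali [NN] used this to describe them in detail, for Ewens permutations with random weights. No such formula exists for $P_1+2P_2+iP_1^{-1}$ or $P_1P_2-P_2P_1+P_3$. We find the limiting eigenvalue distribution of every expression of this kind.

Let $\mathbb F$ be the free group on $g_1,\dots,g_d$. For $a\in M_k(\mathbb C[\mathbb F])$ and a tuple $U$ of unitaries, $a(U)$ is obtained by substituting $U_i$ for $g_i$. Let $\lambda$ be the regular representation, $\tau$ its normalized trace, and $\Delta(a)=\exp\tau(\log|a(\lambda)|)$ the Fuglede–Kadison determinant. The *Brown measure* [Br] is the probability measure $\mu_a$ with
$$\int\log|z-w|\,d\mu_a(w)=\log\Delta(a-z),\qquad z\in\mathbb C.$$

**Theorem 1.** *For every $a\in M_k(\mathbb C[\mathbb F])$, the empirical eigenvalue distribution of $a(P)$ converges weakly in probability to $\mu_a$.*

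A *test tuple* is a tuple of permutation matrices, of any size, in which one entry of one matrix has been multiplied by a number $t$ with $|t|=1$. The value $t=1$ is allowed. Call $b\in M_k(\mathbb C[\mathbb F])$ *admissible* if $b(U)$ is invertible for every test tuple $U$.

For every $a$, the element $a-z$ is admissible for almost every $z$. Indeed, there are countably many circles $(U_t)$ of test tuples, and the eigenvalues of $a(U_t)$ along one circle form a semialgebraic set of dimension at most one.

**Theorem 2.** *If $b$ is admissible, there is a constant $C$ such that*
$$\mathbb P\big(\|b(P)^{-1}\|\le n^C\big)\to1 .$$
*Moreover, $|\det b(P)|^{1/kn}\to\Delta(b)$ in probability.*

Theorem 1 covers, for example, random lifts of any finite directed graph with complex weights, and in particular non-reversible random walks on random lifts. For $a=g_1+\dots+g_d$, the limit is the oriented Kesten–McKay law [HL].

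### Previous results

For self-adjoint $a$, Theorem 1 follows from Nica's asymptotic freeness theorem [Ni]. Bordenave and Collins [BC] proved strong convergence. Neither result determines the eigenvalue distribution of a non-normal polynomial.

Basak, Cook and Zeitouni [BCZ] proved the circular law for $P_1+\dots+P_d$ with $d$ growing. He and Huang [HH] recently proved the oriented Kesten–McKay conjecture of [BCh] for random regular digraphs of fixed degree, which corresponds to the polynomial $g_1+\dots+g_d$. They bound the least singular value below by $e^{-cn}$ at Gaussian rational shifts, using integrality and reduction to finite fields.

For general polynomials, convergence to the Brown measure is known for ensembles whose entries have densities. Cook, Guionnet and Husson [CGH] treated quadratic polynomials in Ginibre matrices, and Han [H1] treated all degrees. Collins, Kitagawa, Miyagawa, Yuan and Zhong [CKMYZ] treated GUE matrices. Han [H2] treated Wigner and i.i.d. matrices with bounded densities.

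To our knowledge, Theorem 1 is the first such result for all polynomials in a discrete ensemble, and the bound $n^C$ is new even for $P_1+\dots+P_d-z$ with $d$ fixed. We obtain no rate of convergence, and we do not treat the random weights of [NN].

### Method

Section 3 replaces $b$ by an irreducible system of equations on the edges of a graph. These systems are sheaves in the sense of Friedman [Fr], and the reduction parallels the one in [H1]. Section 4 shows that solutions are delocalized.

Sections 5 and 6 are the core of the paper. They show that the values of a solution avoid all hypersurfaces. We use a variant of the entropy inequalities of Bowen [Bo] and of Backhausz and Szegedy [BS], who also used Gaussian smoothing.

Section 7 applies this to the Green's function and reverses a transposition. Transposition reversal, an entropy argument against atoms, and the use of the polynomial method as in Section 8 also appear in [HH].

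We write "whp" for "with probability tending to one". Constants do not depend on $n$. Matrices of fixed size carry the Hilbert–Schmidt norm.

## 2. The random graph

The graph of $\sigma$ has vertex set $[n]$ and an edge $(x,i)$, of *type* $i$, from $x$ to $\sigma_ix$. The edges at $x$ are indexed by $h\in\{\pm1,\dots,\pm d\}$:
$$e(x,i)=(x,i),\qquad e(x,-i)=(\sigma_i^{-1}x,i).$$

We use the following standard properties of the Ewens law [ABT].

- It is conjugation invariant, and a transposition changes probabilities by a factor $\theta^{\pm1}$.
- Any $j\le n/2$ prescribed edges are present with probability at most $(C/n)^j$.
- The expected number of cycles is $O(\log n)$. On permutations with at most $\sqrt n$ cycles, the density with respect to the uniform law is $e^{o(n)}$.

Cutting each cycle at a random place and joining the pieces in random order gives a uniform $n$-cycle. Doing this for the parameters $\theta$ and $1$ *couples $\sigma$ to a uniform tuple that differs from it in $O(\log n)$ edges on average*.

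For fixed $m\ge0$, put $D=\{(x,1):x\le m\}$. For $W\subset[n]$, let $e_D(W)$ be the number of edges outside $D$ with both ends in $W$, plus the number of ends of edges of $D$ that lie in $W$.

**Lemma 2.1.** *For each $\varepsilon>0$ there is $\gamma>0$ such that, for every fixed $m$, whp $e_D(W)\le(1+\varepsilon)|W|$ whenever $|W|\le\gamma n$.*

*Proof.* The probability that some set of size $w\le\gamma n$ spans more than $(1+\varepsilon/2)w$ edges is at most
$$\binom nw2^{dw}(Cw/n)^{(1+\varepsilon/2)w}\le\big(C'(w/n)^{\varepsilon/2}\big)^w.$$
For small $\gamma$ the sum over $w$ is $o(1)$. This handles $|W|\ge4m/\varepsilon$.

Whp no connected subgraph of bounded size contains two cycles, or two vertices of $[m]$, or a cycle and a vertex of $[m]$. Then each component $U$ of a bounded set $W$, in the graph with $D$ removed, has $e_D(U)\le|U|$. ∎

We use two results about uniform tuples. Let $L\in M_k(\mathbb C[\mathbb F])$ be self-adjoint.

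**(A)** [BC] The spectrum of $L(P)$ on functions of mean zero lies whp in any given neighbourhood of the spectrum of $L(\lambda)$.

**(B)** [CGTV, Theorem 6.1] There are $C,K$ such that every polynomial $f$ of degree $q\ge1$ satisfies
$$\Big|\frac1{kn}\mathbb E\operatorname{tr}f(L(P))-\tau\big(f(L(\lambda))\big)\Big|\le\frac{Cq^4}n\sup_{[-K,K]}|f| .$$
Here $K$ bounds $\|L(U)\|$ for all unitary tuples $U$. The cited statement omits the constant functions, whose contribution is absorbed in the error.

## 3. Reduction to thick systems

### 3.1 Balanced systems

A *system* $\mathcal S$ consists of finite-dimensional complex spaces $S$ and $E_i=E_{-i}$, and linear maps $p_h:S\to E_h$. It defines a matrix $\delta=(p_i-p_{-i}g_i)_{i\le d}$ over $\mathbb C[\mathbb F]$. We also write $\delta$ for $\delta(P)$, so that for $v:[n]\to S$,
$$(\delta v)(x,i)=p_iv(x)-p_{-i}v(\sigma_ix).$$
We write $\delta(1)$ for the value at the trivial representation.

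The system is *square* if $\dim S=\sum_i\dim E_i$. A *subsystem* is a choice of subspaces $T_0\subset S$ and $T_i=T_{-i}\subset E_i$ with $p_hT_0\subset T_h$. A nonzero square system is *stable* if every nonzero proper subsystem has $\dim T_0<\sum_i\dim T_i$. By the usual Schur argument, nonzero morphisms between stable systems are isomorphisms, and endomorphisms are scalars.

Given inner products, put $A_h=p_hp_h^*$ and $B_h=p_h^*p_h$. The system is *balanced* if
$$\sum_hB_h=I,\qquad A_i+A_{-i}=I\quad(1\le i\le d).\tag{3.1}$$
By King's theorem [Ki, Proposition 6.5], every stable system is balanced for suitable inner products.

**Lemma 3.1.** *It suffices to prove the first assertion of Theorem 2 for the matrix $\delta$ of a stable balanced system.*

*Proof.* Multiplying by invertible matrices over $\mathbb C[\mathbb F]$, or adding identity blocks, affects neither admissibility nor the assertion. For invertible $u$, these operations replace $x+yu^{-1}z$ by $\begin{pmatrix}x&y\\-z&u\end{pmatrix}$. Use $u=1$ to shorten words and $u=g_i$ to remove inverses. This reduces $b$ to $c_0+\sum c_ig_i$, with $c_i\in M_l(\mathbb C)$.

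Now take
$$S=\Big\{(u,w_1,\dots,w_d):c_0u+\sum_iw_i=0\Big\},\qquad E_i=\mathbb C^l,\qquad p_i=w_i,\qquad p_{-i}=c_iu.$$
The block rows of $\delta$ sum to $-bu$. Eliminating $w_1,\dots,w_{d-1}$ shows that $\delta$ is equivalent to $b\oplus I$.

Since $\delta(1)$ is invertible, all subsystems have $\dim T_0\le\sum\dim T_i$. A maximal chain of square subsystems therefore has stable quotients. It makes $\delta$ block triangular, with admissible diagonal blocks $\delta_j$, and $\|\delta(P)^{-1}\|\le C\prod_j(1+\|\delta_j(P)^{-1}\|)$. ∎

From now on all systems are balanced. Given Hermitian operators $\Phi_x$ on $S$ at the vertices of a graph, and $\Phi_e$ on $E_i$ at its edges of type $i$, define the *energy*
$$\mathcal E(\Phi)=\sum_{x,h}\|\Phi_{e(x,h)}p_h-p_h\Phi_x\|^2 .$$
For a finitely supported family $Q$ of orthogonal projections, expanding the square and using (3.1) gives
$$\mathcal E(Q)=\sum_e\operatorname{rk}Q_e-\sum_x\operatorname{rk}Q_x+2\sum_{x,h}\|(I-Q_{e(x,h)})p_hQ_x\|^2.\tag{3.2}$$

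A subsystem is *reducing* if also $p_h^*T_h\subset T_0$. Reducing subsystems are balanced, and are closed under sums and orthogonal complements. By (3.2) on the one-vertex graph, a balanced system is stable exactly when it has no nonzero proper reducing subsystem.

### 3.2 A dichotomy on the tree

Consider the Cayley tree of $\mathbb F$, with edges $(x,i)$ from $x$ to $xg_i$. Call its vertices and edges *nodes*, a vertex being adjacent to its $2d$ edges. Place $S$ at each vertex and $E_i$ at each edge of type $i$.

The algebraic direct sum $\mathcal V$ of these spaces is a module over the algebra generated by the projections onto nodes and the maps $p_h,p_h^*$ between individual adjacent nodes. The nodewise orthogonal complement of a submodule is a submodule. Hence $\mathcal V$ is semisimple, and it is the orthogonal sum of its isotypic components $\mathcal V_\iota$. The support $Y_\iota$ of $\mathcal V_\iota$ is the support of a simple module, so it is connected.

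Left translations permute the components. There are finitely many orbits of nodes, and finitely many components at each node. So there are finitely many orbits of components, and the stabilizer $\mathbb F_\iota$ acts freely on $Y_\iota$ with finitely many orbits.

Call $\mathcal S$ *thick* if every $\mathbb F_\iota$ is nonabelian. Equivalently, the support of every simple submodule has exponential growth. This property passes to direct sums and to reducing subsystems.

**Lemma 3.2.** *If $\mathcal S$ is stable but not thick, and $\delta$ is admissible, then $\|\delta(U)^{-1}\|\le C$ for all unitary tuples $U$.*

*Proof.* The sum of the components in one orbit defines a reducing subsystem, so there is only one orbit. Fix $\iota$ and write $\mathbb F_\iota=\langle w\rangle$, possibly with $w=1$. Then
$$S=\bigoplus_x\mathcal V_\iota(x),\qquad E_i=\bigoplus_y\mathcal V_\iota(y,i),$$
where $x,y$ run over representatives of $\mathbb F_\iota\backslash\mathbb F$.

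The block of $p_i$ from $x$ to $y$ vanishes unless $yx^{-1}\in\mathbb F_\iota$. The block of $p_{-i}$ vanishes unless $yg_ix^{-1}\in\mathbb F_\iota$. Multiply the block rows of $\delta$ by $y$ on the left, and the block columns by $x^{-1}$ on the right. The result is a matrix Laurent polynomial $b'(w)$.

If $w=1$ we are done. Otherwise, take a cycle spelling the cyclic reduction of $w$, extend it to a tuple of permutations, and put a phase on one of its edges. This shows that every $t$ with $|t|=1$ is an eigenvalue of $w(U)$ for some test tuple $U$. Hence $b'(t)$ is invertible on the unit circle. The spectral theorem gives $\|\delta(U)^{-1}\|\le\max_{|t|=1}\|b'(t)^{-1}\|$ for all unitary $U$. ∎

**Lemma 3.3.** *If $\mathcal S$ is thick, there is $c>0$ such that every finitely supported Hermitian family on the tree satisfies*
$$\mathcal E(\Phi)\ge c\sum_{\text{nodes }u}\|\Phi_u\|^2.\tag{3.3}$$

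*Proof.* Let $\mathfrak A$ be the space of all Hermitian families of zero energy, with no growth condition. These are module endomorphisms. By Schur's lemma, $\Psi\in\mathfrak A$ acts on $\mathcal V_\iota\cong(\text{simple})\otimes\mathbb C^r$ through the second factor. So the function
$$f_\iota^\Psi(u)=\|\Psi_u|_{\mathcal V_\iota(u)}\|\big/\sqrt{\dim\mathcal V_\iota(u)}$$
is constant on $Y_\iota$.

Take the families of zero energy on the ball $B(u,R)$ and restrict them to $B(u,1)$. These finite-dimensional spaces decrease with $R$, and so stabilize. The same holds with any radius in place of $1$. Extending successively shows that the stable space is the restriction of $\mathfrak A$.

By finite dimensionality, there are therefore $R,C$ with the following property. For every $\Phi$ and $u$, some $\Psi\in\mathfrak A$ has squared distance from $\Phi$ on $B(u,1)$ at most $C$ times the energy of $\Phi$ in $B(u,R)$. Summing over $u$ gives
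$$\sum_\iota\ \sum_{u\sim u'\text{ in }Y_\iota}|f^\Phi_\iota(u)-f^\Phi_\iota(u')|^2\le C\mathcal E(\Phi).$$
Each $Y_\iota$ is nonamenable, and there are finitely many up to translation. So the left side is at least $c\sum_{\iota,u}f_\iota^\Phi(u)^2\ge c'\sum_u\|\Phi_u\|^2$. ∎

We record two consequences for a thick system.

First, $0<A_h<I$, so *every $p_h$ is onto*. Indeed, suppose $A_hu=0$ with $u\neq0$, and put $w=p_{-h}^*u$. Then $B_{-h}w=w$, so all the other maps $p_{h'}$ kill $w$. The projections onto $w$ at a vertex $x$ and onto $u$ at $e(x,-h)$ have zero energy, contradicting (3.3).

Second, whp every Hermitian family on the graph of $\sigma$ satisfies
$$\mathcal E(\Phi)\ge c\sum_x\|\Phi_x-\bar\Phi\|^2-C\sqrt n\,\max_u\|\Phi_u\|^2,\qquad\bar\Phi=\frac1n\sum_x\Phi_x.\tag{3.4}$$
To see this, note that $\mathcal E$ is the quadratic form of a matrix over $\mathbb R[\mathbb F]$. For uniform tuples, (3.3) and (A) give (3.4) without the last term. The coupling of Section 2 gives the general case.

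Call $\sigma$ *good* if (3.4) holds and every $\sigma_i$ has at most $\sqrt n$ cycles.

## 4. Delocalization

Let $\mathcal S$ be thick. For $v:[n]\to S$, put
$$N_v(t)=\#\{x:|v(x)|>t\},\qquad\|v\|_\alpha=\Big(\frac1n\sum_x|v(x)|^\alpha\Big)^{1/\alpha}.$$

**Lemma 4.1.** *There are $L>1$ and $\varepsilon,\gamma>0$ such that, for every fixed $m$, whp the following holds for all $v$ and all $t>0$. If $|\delta v|\le t/L$ outside $D$, then*
$$N_v(t/L)\ge\min\{(1+\varepsilon)N_v(t),\ \gamma n\}.$$

*Proof.* Work on the event of Lemma 2.1. Let $W=\{|v|>t/L\}$ and $W'=\{|v|>t\}$, and suppose $|W|\le\gamma n$. Call an edge end $(x,h)$ *active* if $x\in W'$ and $|p_hv(x)|>2t/L$. Define projections as follows, all others being zero.

- For $x\in W'$, $Q_x$ projects onto $\mathbb Cv(x)$.
- If $e\notin D$ has an active end, $Q_e$ projects onto $\mathbb Cp_hv(x)$ for one such end. Both endpoints of $e$ then lie in $W$.
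- For $e\in D$, $Q_e$ projects onto the span of the vectors $p_hv(x)$ at its active ends.

Then $\sum_e\operatorname{rk}Q_e\le e_D(W)$ and $\|(I-Q_{e(x,h)})p_hQ_x\|\le2/L$. By (3.2),
$$\mathcal E(Q)\le(1+\varepsilon)|W|-|W'|+16dL^{-2}|W'| .$$

For a lower bound, note that the energy is additive over the connected components $U$ of $W'$. Regard the edges leaving $U$ as pendant. Cut at most $\varepsilon|U|$ further edges so that $U$ stays connected and has at most one cycle. Each cut edge becomes two pendant edges carrying $Q_e$, with zero at the new endpoints. The energy changes by $O(\varepsilon|U|)$.

The universal cover of the resulting graph embeds in the Cayley tree, and it is either the graph itself or a $\mathbb Z$-cover. Apply (3.3) to the lift of $Q$, truncated to a growing number of periods in the second case. This gives $\mathcal E(Q)\ge(c-C\varepsilon)|W'|$.

For small $\varepsilon$ and large $L$, the two bounds give $|W|\ge(1+\varepsilon)|W'|$. ∎

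**Corollary 4.2.** *For every sufficiently small $\alpha>0$ there is $C$ such that, whp, $\|v\|_{2\alpha}\le C\|v\|_\alpha$ for all $v$ with $\delta v=0$ outside $D$.*

*Proof.* At $t_0=(2/\gamma)^{1/\alpha}\|v\|_\alpha$ we have $N_v(t_0)<\gamma n$. Hence $N_v(L^jt_0)\le(1+\varepsilon)^{-j}n$ for all $j\ge0$. Take $L^{2\alpha}<1+\varepsilon$ and sum. ∎

## 5. Rigidity of limit laws

Let $\mathcal S$ be thick and $m$ fixed. Let $\mu$ be a law on $S$ with a finite moment of some order $\alpha\in(0,1]$. We call $\mu$ a *limit law* if, along a subsequence of $n$, there are

- sets $\Omega_n$ of good tuples with $\mathbb P(\Omega_n)\ge1/n$, and
- functions $v_\sigma:[n]\to S$ for $\sigma\in\Omega_n$, with $\delta v_\sigma=0$ outside $D$,

such that the empirical law of the values of $v_\sigma$ tends weakly to $\mu$, uniformly in $\sigma\in\Omega_n$. The projection of a limit law onto a reducing subsystem is a limit law of that subsystem.

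Let $X$ have law $\mu$ and put $X_h=p_hX$. Then $X_h$ and $X_{-h}$ have the same law.

**Theorem 5.1.** *Suppose $\delta(1)$ is invertible. If a nonzero complex polynomial vanishes on a set of positive $\mu$-measure, then the projection of $X$ onto some nonzero reducing subsystem is almost surely zero.*

The random graph enters the proof through two inequalities. The first says that, for bounded measurable Hermitian-valued functions $\varphi$ on $S$ and $\varphi_i$ on $E_i$,
$$\sum_h\mathbb E\|\varphi_{|h|}(X_h)p_h-p_h\varphi(X)\|^2\ge c\,\mathbb E\|\varphi(X)-\mathbb E\varphi(X)\|^2.\tag{5.1}$$
For continuous functions this is the limit of (3.4). The general case follows by approximation in $L^2$. The second inequality is Lemma 5.3 below.

### 5.1 Gaussian observations

We now view all spaces as real Euclidean spaces. The letter $\zeta$ denotes standard Gaussian noise, independent of the signal. For a random vector $\xi$ and a positive definite $R$, put
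$$\mathsf C(\xi;R)=\operatorname{Cov}(\xi\mid\xi+R^{-1/2}\zeta),\qquad K(\xi;R)=\mathbb E\,\mathsf C(\xi;R).$$
The matrix $R^{1/2}\mathsf CR^{1/2}$ is a conditional covariance of $\zeta$. So each of its moments is bounded in terms of the dimension alone.

Let $\mathcal I(\xi;s)$ be the mutual information between $\xi$ and $\sqrt s\,\xi+\zeta$. If $\xi$ has a finite $\alpha$-moment, then $\mathcal I(\xi;s)$ is finite and tends to $0$ with $s$. Indeed, let $\kappa$ be the lattice point nearest to $\sqrt s\,\xi$. Then $\mathcal I\le H(\kappa)+\frac12\mathbb E|\sqrt s\,\xi-\kappa|^2$, and the Shannon entropy satisfies $H(\kappa)\le t\,\mathbb E|\kappa|^\alpha+\log\sum_ze^{-t|z|^\alpha}$ for every $t>0$.

We use the differentiation formulas of [GSV, PP]:
$$\partial_s\mathcal I(\xi;s)=\tfrac12\operatorname{tr}K(\xi;s),\qquad \dot K=-\mathbb E[\mathsf C\dot R\,\mathsf C]\quad\text{along a path of matrices }R.\tag{5.2}$$
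They are usually stated under moment assumptions. To extend them to our setting, condition first on an observation of precision $\epsilon I<R$. The conditional law has all moments, and precisions of independent observations add. Apply the integrated formulas conditionally and average.

**Lemma 5.2.** *Let $\xi_j$ be random vectors in a fixed space, and let $R_j,R_j'$ lie in a compact set of positive definite matrices. In any joint limit in law of $\mathsf C(\xi_j;R_j)$ and $\mathsf C(\xi_j;R_j')$, the two matrices almost surely have the same range.*

*Proof.* Let $\pi,\pi'$ be the two posterior laws, $\mathsf C,\mathsf C'$ their covariances, and $\nu$ the law of $\xi_j$. Let $\mathcal B$ be the ball of radius $r$ about $\xi_j$. With probability $1-o_r(1)$, uniformly in $j$, the noises have norm at most $r$ and $\pi'(\mathcal B)\ge\frac12$.

On that event, Bayes' formula gives $\pi'\ge c_r\nu/\nu(\mathcal B)$ and $\pi\le C_r\nu/\nu(\mathcal B)$ on $\mathcal B$. So $\pi'\ge c_r'\pi$ on $\mathcal B$.

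Write $\mathsf C=\frac12\iint(w-w')(w-w')^T\,d\pi\,d\pi$. A posterior sample differs from the observation by a Gaussian vector. Hence the part of this integral outside $\mathcal B\times\mathcal B$ has expected norm $o_r(1)$, uniformly in $j$.

Thus for every $\eta>0$ there is $c>0$ with $\mathbb P\big(\mathsf C'\ge c(\mathsf C-\eta I)\big)\ge1-\eta$ for all $j$. This passes to the limit and gives $\ker\mathsf C'\subset\ker\mathsf C$ there. The reverse inclusion follows by symmetry. ∎

### 5.2 The entropy inequality and its defect

**Lemma 5.3.** *For every $s>0$, $\ \mathcal I(X;s)\ge\sum_{i=1}^d\mathcal I(X_i;s)$.*

*Proof.* Let $f(w)=\sqrt s\,w1_{|w|\le r}$, where $r$ is not an atom of any $|X_i|$. Put $Y_h=f(X_h)+\zeta_h$ with independent noises. Let $q_i$ be the common law of $Y_i$ and $Y_{-i}$, and let $q$ be the law of $(Y_h)_h$. Write $I(\cdot\,;\cdot)$ for mutual information. We claim that
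$$\mathrm{KL}\Big(q\,\Big\|\bigotimes_hq_{|h|}\Big)\le\sum_iI(X_i;Y_i).\tag{5.3}$$

Compare two laws on graphs with labelled edges. Under $\mathbf P$, the tuple $\sigma$ is uniform on $\Omega_n$, and $(x,i)$ has label $f(p_iv_\sigma(x))$ plus independent noise. Under $\mathbf Q$, the tuple is uniform among all tuples, and the labels are independent with laws $q_i$. Since $\Omega_n$ has uniform measure $e^{-o(n)}$,
$$\mathrm{KL}(\mathbf P\|\mathbf Q)=n\sum_iI(X_i;Y_i)+o(n).$$

Fix finite partitions of the $E_i$, and let $J$ be the corresponding quantized version of the left side of (5.3). Let $\mathcal A$ be the event that the empirical law of the $2d$ quantized labels around a vertex is within $o(1)$ of the quantization of $q$. There are $o(n)$ loops, and each noise variable affects at most two vertices. So $\mathbf P(\mathcal A)\to1$ if the tolerance decreases slowly.

Under $\mathbf Q$, the sequence of incoming labels of type $i$ is a uniform rearrangement of the outgoing sequence. After quantization, it is therefore an independent i.i.d. sequence conditioned to have the same empirical law as the outgoing one. For the empirical laws that occur on $\mathcal A$, the conditioning event has probability $e^{-o(n)}$. Sanov's theorem now gives $\mathbf Q(\mathcal A)\le e^{-nJ+o(n)}$.

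The inequality $\mathrm{KL}(\mathbf P\|\mathbf Q)\ge-\mathbf P(\mathcal A)\log\mathbf Q(\mathcal A)-\log2$ yields $J\le\sum_iI(X_i;Y_i)$. Refining the partitions proves (5.3).

Let $r\to\infty$. The left side of (5.3) is lower semicontinuous, and $I(X_i;Y_i)\le H(1_{|X_i|\le r})+\mathcal I(X_i;s)$. So (5.3) holds for $r=\infty$. Since $w\mapsto(p_hw)_h$ is an isometry, the left side then equals $2\sum_i\mathcal I(X_i;s)-\mathcal I(X;s)$. ∎

Let $\Pi_h$ be the projection onto $S_h=\operatorname{ran}p_h^*$. On $S_h$ the operator $B_h$ is positive definite. For $0\le t\le1$, define on $S_h$
$$R_{h,t}=I+t(B_h-I),\qquad\mathsf C_h(s,t)=\mathsf C(\Pi_hX;sR_{h,t}),\qquad K_h=\mathbb E\,\mathsf C_h .$$
With $Y=X+s^{-1/2}\zeta$, put
$$\omega_h(s)=\operatorname{tr}B_hK_h(s,0)-\operatorname{tr}B_hK(X;s)=\mathbb E\big|\mathbb E[X_h|Y]-\mathbb E[X_h|\Pi_hY]\big|^2 .$$
The *defect* at scale $s$ is the nonnegative quantity
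$$\mathcal D(s)=\sum_h\Big(s\,\omega_h(s)+\frac12\int_0^1\mathbb E\big\|[B_h,s\,\mathsf C_h(s,t)]\big\|^2dt\Big).$$

**Lemma 5.4.** *For every $s>0$,*
$$\int_0^s\mathcal D(u)\frac{du}u\le\sum_hs\operatorname{tr}K(X_h;s)\le C.\tag{5.4}$$

*Proof.* Fix $h$, and write $B,R,\mathsf C,K$ for $B_h,R_{h,t},\mathsf C_h(u,t),K_h(u,t)$. By (5.2),
$$\partial_tK=-u\,\mathbb E[\mathsf C(B-I)\mathsf C],\qquad\partial_uK=-\mathbb E[\mathsf CR\,\mathsf C].$$
Substituting $R=I+t(B-I)$ gives the identity
$$\partial_t\operatorname{tr}(BRK)+\partial_u\big(u\operatorname{tr}B(I-B)K\big)=u\,\mathbb E\operatorname{tr}(B^2\mathsf C^2-B\mathsf CB\mathsf C)=\frac u2\,\mathbb E\|[B,\mathsf C]\|^2.\tag{5.5}$$

The map $p_hB^{-1/2}:S_h\to E_h$ is unitary, so $p_hK_h(u,1)p_h^*=K(X_h;u)$. Hence
$$\operatorname{tr}B^2K_h(u,1)=\operatorname{tr}A_hK(X_h;u).$$
Also $R\ge B$, and $K$ decreases as the precision increases. Therefore
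$$0\le\operatorname{tr}B(I-B)K_h(u,t)\le\operatorname{tr}BK_h(u,1)=\operatorname{tr}K(X_h;u).$$

Integrate (5.5) over $t\in[0,1]$ and $u\in[u_0,s]$, add $\int_{u_0}^s\omega_h$, and sum over $h$. By (3.1),
$$\int_{u_0}^s\mathcal D(u)\frac{du}u\le\int_{u_0}^s\Big(\sum_i\operatorname{tr}K(X_i;u)-\operatorname{tr}K(X;u)\Big)du+\sum_hs\operatorname{tr}K(X_h;s).$$
As $u_0\to0$, the integral on the right tends to $2\sum_i\mathcal I(X_i;s)-2\mathcal I(X;s)$. This is at most $0$ by Lemma 5.3. ∎

We use (5.4) twice. Boundedness gives scales at which the defect is small. An algebraic constraint then forces the middle term of (5.4) to tend to zero along these scales, so the defect vanishes altogether.

### 5.3 Proof of Theorem 5.1

Choose a nonzero polynomial $F$ of least degree whose zero set $Z$ has $\mu(Z)>0$. If a directional derivative $\partial_wF$ vanishes $\mu$-almost everywhere on $Z$, it vanishes identically.

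Take the largest reducing subsystem along which $F$ is translation invariant. It is proper, because $F$ is not constant. Replace $\mathcal S$ by its orthogonal complement, and $X$ by its projection. Now $F$ is invariant along no nonzero reducing subsystem, and we must show that $X=0$.

**Step 1: structure at scales of small defect.** By (5.4), there are $s_j\to\infty$ and $t_j\in[0,1]$ such that, for all $h$,
$$s_j\omega_h(s_j)\to0,\qquad\mathbb E\|[B_h,s_j\mathsf C_h(s_j,t_j)]\|^2\to0 .$$
Put $\xi=\sqrt{s_j}X$ and $Y=\xi+\zeta$. Using the same noise throughout, let
$$\mathsf C=\mathsf C(\xi;I),\qquad\mathsf C_h^t=\mathsf C(\Pi_h\xi;R_{h,t}),\qquad\Sigma_h=p_h\mathsf C_h^1p_h^*.$$
Extend $\mathsf C_h^t$ by zero to $S$. Note that $\Sigma_h$ is the posterior covariance of $p_h\xi$ observed in standard noise.

Consider
$$G(y)=\mathbb E[\Pi_h\xi\mid Y=y]-\mathbb E[\Pi_h\xi\mid\Pi_hY=\Pi_hy].$$
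We have $\mathbb E|G(Y)|^2\to0$ and $\nabla G(Y)=\Pi_h\mathsf C-\mathsf C_h^0$. The function $G$, its first two derivatives, and the logarithmic gradient of the density of $Y$ are combinations of conditional cumulants of $\zeta$. So each of their moments is bounded uniformly in $j$. Integration by parts gives
$$\mathbb E\|\nabla G(Y)\|^2\le C\big(\mathbb E|G(Y)|^2\big)^{1/2}\to0 .$$

Pass to a subsequence along which $\mathsf C,\mathsf C_h^0,\mathsf C_h^{t_j},\mathsf C_h^1$ converge jointly in law. In the limit, let $T$ be the range of $\mathsf C$. By Lemma 5.2, the other three matrices have a common range $T^h$.

The limiting relation $\Pi_h\mathsf C=\mathsf C_h^0$ and its transpose give $\Pi_hT=T^h\subset T$. The vanishing commutator gives $B_hT^h=T^h$. So the limit of $\Sigma_h$ has range $p_hT$, and $p_h^*p_hT\subset T$.

These relations pass to complex spans. Let $Q$ and $Q_h$ project onto the complex spans of $T$ and $p_hT$. Then
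$$Q_hp_h=p_hQ,\tag{5.6}$$
and $Q_h,Q_{-h}$ have the same law, because $\Sigma_h,\Sigma_{-h}$ do.

**Step 2: tangency.** Write $\widetilde{\mathsf C}$ and $\widetilde\Sigma_h$ for the complex Hermitian conditional covariances. Each is a linear function of the real covariance, and its range is the complex span of the real range. Put
$$\ell=1_Z(X)\,\frac{dF(X)}{1+|dF(X)|}.$$
We claim that $\mathbb E[\ell\,\widetilde{\mathsf C}\,\ell^*]\to0$.

Let $X'$ be a conditionally independent copy of $X$ given $Y$, and put $U=\sqrt{s_j}(X'-X)$. It is a difference of two standard Gaussian vectors, so its moments are bounded. Also $\mathbb E[\ell\,\widetilde{\mathsf C}\,\ell^*]\le\mathbb E|\ell U|^2$.

Approximating $1_Z$ in $L^2(\mu)$ by bounded continuous functions shows that
$$\mathbb P(X\in Z,\ X'\notin Z)=\mathbb E\operatorname{Var}(1_Z(X)\mid Y)\to0.$$
On the event $X,X'\in Z$, Taylor's formula shows that $dF(X)U\to0$ in probability. This proves the claim.

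**Step 3: the defect vanishes.** For $\eta>0$, let $\pi_\eta(M)=M(M+\eta)^{-1}$ and put
$$\varphi(X)=\mathbb E[\pi_\eta(\widetilde{\mathsf C})\mid X],\qquad\varphi_{|h|}(X_h)=\mathbb E[\pi_\eta(\widetilde\Sigma_h)\mid X].$$
The second function is determined by the law of $X_h$, so it is the same for $h$ and $-h$.

Let $j\to\infty$ and then $\eta\to0$. By Jensen's inequality and (5.6), the left side of (5.1) tends to zero. Hence $\varphi(X)\to\Phi:=\mathbb EQ$ in $L^2$. By Step 2,
$$\mathbb E[\ell\varphi(X)\ell^*]\le\eta^{-1}\mathbb E[\ell\,\widetilde{\mathsf C}\,\ell^*]\to0 .$$
So $\ell\Phi=0$ almost surely. By the minimality of its degree, $F$ is invariant along $\operatorname{ran}\Phi$.

Taking expectations in (5.6) shows that $\operatorname{ran}\Phi$ and the spaces $\operatorname{ran}\mathbb EQ_i$ form a reducing subsystem. Therefore $\Phi=0$, and so $Q=0$ and $Q_h=0$. By uniform integrability,
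$$s_j\operatorname{tr}K(X;s_j)\to0,\qquad s_j\operatorname{tr}K(X_h;s_j)\to0.\tag{5.7}$$
Now (5.4) gives $\mathcal D(s)=0$ for almost every $s$.

**Step 4: independence.** Fix such an $s$. As in Step 1, $\omega_h(s)=0$ implies that $\mathsf C(X;s)$ commutes with $\Pi_h$. Also $\mathsf C_h(s,t)$ commutes with $B_h$ for some $t$. By continuity, both statements hold for every value of the observation.

A posterior covariance with precision $R$ is the Hessian of the log-Laplace transform of the prior weighted by $e^{-\langle w,Rw\rangle/2}$. If this Hessian is everywhere block diagonal, the weighted measure is a product. If $R$ is block diagonal too, the prior is a product. Hence, *for every $h$, the components of $X$ in the eigenspaces of $B_h$ are independent*.

**Step 5: $X$ is Gaussian.** This step is in the spirit of the Darmois–Skitovich theorem. For a random vector $\xi$, let $\psi=\log|\mathbb Ee^{i\langle\cdot,\xi\rangle}|$. Let $\mathcal H(\xi)$ be the smallest space of real symmetric operators modulo which the distributional Hessian of $\psi$ is constant near $0$. It has three properties.

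- $\mathcal H(M\xi)=M\mathcal H(\xi)M^T$ for invertible $M$.
- If $\xi$ has independent orthogonal components, then $\mathcal H(\xi)$ is the direct sum of the spaces of the components.
- If $\mathcal H(\xi)=0$, the difference of two independent copies of $\xi$ is Gaussian. Then $\xi$ is Gaussian by Cramér's theorem.

Suppose $\mathcal H(X)\ne0$, and consider its nonzero elements $M$ of least rank. By Step 4, the range of such an $M$ lies in a single eigenspace of each $B_h$. The eigenvalues $a_h(M)$ are nonnegative and sum to $1$.

If $a_h(M)>0$, then $p_hMp_h^*$ belongs to $\mathcal H(X_h)=\mathcal H(X_{-h})$. So there is $M'\in\mathcal H(X)$ of the same rank with
$$p_{-h}\operatorname{ran}M'=p_h\operatorname{ran}M,\qquad a_{-h}(M')=1-a_h(M).$$

Choose $M$ and $h$ so that $a=a_h(M)$ is the least positive value that occurs. The values $a_{h'}(M')$ with $h'\ne-h$ sum to $a$. So exactly one of them is nonzero, and it equals $a$. Repeat the construction with $M'$ and that $h'$.

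This produces an infinite non-backtracking path in the tree. At its vertices, place the projections onto the complex spans of the successive ranges. At its edges, place the projections onto their images under the maps $p_h$. The restriction of this family to a segment has energy only at the two ends. For a long segment this contradicts (3.3).

So $X$ is Gaussian, and (5.7) forces its covariance to vanish. Thus $X$ is a constant $w$ with $p_iw=p_{-i}w$ for all $i$. Since $\delta(1)$ is invertible, $w=0$. ∎

## 6. Anticoncentration

Let $\mathcal S_j$ be finitely many pairwise non-isomorphic thick stable systems, with each $\delta_j(1)$ invertible. Fix $\alpha\le1$ for which Corollary 4.2 holds for all of them. Fix also $m$, integers $k_j$, and a degree $q$.

Call functions $w_{j,l}:[n]\to S_j$, $l\le k_j$, *normalized* if $\delta_jw_{j,l}=0$ outside $D$ and
$$\|w_{j,l}\|_\alpha\le1,\qquad\Big\|\sum_lc_lw_{j,l}\Big\|_\alpha\ge\max_l|c_l|\quad\text{for all }c\in\mathbb C^{k_j}.$$
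Every linear space of such solutions has a normalized basis: maximize the absolute determinant over bases in the unit ball. Write $W(y)=(w_{j,l}(y))_{j,l}$.

**Proposition 6.1.** *Let $\eta_n\to0$. The supremum, over normalized families and nonzero complex polynomials $F$ of degree at most $q$, of*
$$\frac1n\#\big\{y:\operatorname{dist}\big(W(y),\{F=0\}\big)\le\eta_n\big\}$$
*tends to $0$ in probability.*

*Proof.* Suppose not. Then, along a subsequence and with probability at least $\rho>0$, the tuple $\sigma$ is good for $\bigoplus_j\mathcal S_j^{k_j}$, satisfies Corollary 4.2, and has a pair $(W,F)$ for which the proportion exceeds $\rho$.

Scale $F$ so that its coefficient vector has norm one. The pairs (empirical law of $W$, $F$) lie in a compact metric space. By the pigeonhole principle, along a further subsequence they converge uniformly to some $(\mu,F)$ on sets of probability at least $1/n$. Then $\mu$ is a limit law and $\mu(F=0)\ge\rho$.

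By Theorem 5.1, the projection of $X$ onto a nonzero reducing subsystem vanishes. This projection is an endomorphism of $\bigoplus_j\mathcal S_j\otimes\mathbb C^{k_j}$. By Schur's lemma it acts only on the factors $\mathbb C^{k_j}$. Hence $\sum_lc_lX_{j,l}=0$ for some $j$ and some $c\ne0$.

But Corollary 4.2 gives uniform integrability of $\alpha$-th powers. So $\mathbb E|\sum_lc_lX_{j,l}|^\alpha\ge\max_l|c_l|^\alpha>0$, a contradiction. ∎

## 7. The least singular value

By Lemmas 3.1 and 3.2, we may assume that $\mathcal S$ is thick and stable and that $\delta$ is admissible. In particular, $\delta$ is invertible for *every* tuple of permutations.

### 7.1 The dual system

The dual $\mathcal S^\vee$ has edge spaces $E_i^*$ and vertex space
$$S^\vee=\Big\{(u_h)\in\bigoplus_hE_h^*:\ \sum_h\operatorname{sgn}(h)\,u_h\circ p_h=0\Big\}.$$
Its maps $p_h^\vee$ are the coordinate projections. Up to signs and complex conjugation, $S^\vee$ is the orthogonal complement of the isometric copy of $S$ in $\bigoplus_hE_h$. It follows that $\mathcal S^\vee$ is balanced.

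A submodule on the tree is determined by its edge subspaces. The only condition on them is that their direct sum at each vertex be invariant under the projection onto $S$. This condition is the same for $S$ and for its orthogonal complement. So the submodules of $\mathcal S$ and $\mathcal S^\vee$ correspond, with the same edge supports. Hence $\mathcal S^\vee$ is thick and stable.

Let $\bar v(x,i)=\frac12(p_iv(x)+p_{-i}v(\sigma_ix))$, and define $\bar u$ likewise for $u:[n]\to S^\vee$. Summing the defining relation of $S^\vee$ over the vertices gives Green's identity,
$$\sum_e\Big(\langle\delta^\vee u(e),\bar v(e)\rangle+\langle\bar u(e),\delta v(e)\rangle\Big)=0.\tag{7.1}$$
Since $\delta$ is onto, this shows that $\delta^\vee$ is injective, and hence invertible, for every tuple of permutations.

Relabel the generators so that $E=E_1\ne0$. For $c\in E$ and $\ell\in E^*$, put
$$v_{x,c}=\delta^{-1}(c1_{(x,1)}),\qquad u_{x,\ell}=(\delta^\vee)^{-1}(\ell1_{(x,1)}),$$
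$$g(y,x)c=\bar v_{x,c}(y,1),\qquad g^\vee(y,x)\ell=\bar u_{x,\ell}(y,1).$$
By (7.1), $g^\vee(y,x)=-g(x,y)^T$. There are two cases.

*Case A: $\mathcal S\not\cong\mathcal S^\vee$.* Put $\mathfrak g=\operatorname{End}(E)$. Let $V_x(y)$ list the values $v_{x,c}(y)$ and $u_{x,\ell}(y)$, for $c$ and $\ell$ in fixed bases.

*Case B: $\mathcal S\cong\mathcal S^\vee$.* An isomorphism is a family of invertible maps $\beta_i:E_i\to E_i^*$ with
$$\sum_h\operatorname{sgn}(h)\langle\beta_{|h|}p_hw,p_hw'\rangle=0\qquad(w,w'\in S).$$
The transposes satisfy the same condition, so $\beta_1^T=\pm\beta_1$ by Schur's lemma. Thus $Y^\dagger=\beta_1^{-1}Y^T\beta_1$ is an involution of $\operatorname{End}(E)$. From $g^\vee=\beta_1g\beta_1^{-1}$ we get $g(x,y)=-g(y,x)^\dagger$. Put $\mathfrak g=\{Y:Y^\dagger=-Y\}$, and let $V_x(y)$ list only the values $v_{x,c}(y)$.

In both cases $\mathfrak g$ contains the inverses of its invertible elements, and the form $\operatorname{tr}(YY')$ is nondegenerate on $\mathfrak g$. For $y\ne x$ we have $g(y,x)c=p_1v_{x,c}(y)$, and $p_1$ is onto. Therefore
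$$g(x,y)+g(y,x)=\Lambda V_x(y)\qquad(y\ne x),\tag{7.2}$$
where $\Lambda$ is a fixed linear map *onto* $\mathfrak g$.

### 7.2 One transposition

For $x\ne y$, put
$$M(x,y)=g(x,x)+g(y,y)-g(x,y)-g(y,x)\in\mathfrak g.$$
Exchanging the values $\sigma_1x$ and $\sigma_1y$ replaces $\delta$ by $\delta'=\delta+\mathsf U\mathsf V$, where
$$\mathsf Uc=c\,(1_{(x,1)}-1_{(y,1)}),\qquad\mathsf Vv=p_{-1}v(\sigma_1x)-p_{-1}v(\sigma_1y).$$
Directly from the definitions, $M(x,y)=I+\mathsf V\delta^{-1}\mathsf U$. This matrix is invertible because $\delta'$ is. In particular, the determinant does not vanish identically on $\mathfrak g$. After the exchange, the corresponding matrix is
$$M'(x,y)=I-\mathsf V\delta'^{-1}\mathsf U=M(x,y)^{-1}.\tag{7.3}$$

**Lemma 7.1.** *There is $C_1$ such that whp $\|M(1,2)\|\le n^{C_1}$.*

*Proof.* Put $\eta=n^{-1-1/\alpha}$ and $m=\dim\mathfrak g+1$. Call $(x,y)$ *bad* if $M(x,y)$ is within $\eta$ of a singular element of $\mathfrak g$. Consider the set
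$$\{(Y-M_x)_{x\le m}:\ Y\in\mathfrak g,\ M_x\in\mathfrak g\text{ singular}\}\subset\mathfrak g^m .$$
Its dimension is at most $\dim\mathfrak g+m(\dim\mathfrak g-1)<m\dim\mathfrak g$. So it lies in a fixed hypersurface.

Suppose $y>m$ and $(x,y)$ is bad for all $x\le m$. Taking $Y=g(y,y)$ shows that $(\Lambda V_x(y)-g(x,x))_{x\le m}$ is within $C\eta$ of that hypersurface. Since $\Lambda$ is onto, $(V_x(y))_{x\le m}$ is within $C\eta$ of a hypersurface of bounded degree. This hypersurface depends on $\sigma$ but not on $y$.

The functions $v_{x,c}$, for $x\le m$ and $c$ in the basis, are linearly independent. Replace them by a normalized basis of their span, and in Case A do the same for the $u_{x,\ell}$. A normalized function $w$ has $\max|w|\le n^{1/\alpha}$, and its coefficients in the old basis are the coordinates of $\delta w$ (or $\delta^\vee w$). So the change of basis has norm $O(n^{1/\alpha})$.

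Hence $W(y)$ is within $C/n$ of a hypersurface of bounded degree. By Proposition 6.1, the expected proportion of such $y$ is $o(1)$.

Choose $x_1,\dots,x_m,y$ independently and uniformly in $[n]$. Jensen's inequality, conditionally on $(\sigma,y)$, and conjugation invariance give
$$\mathbb P\big((x_1,y)\text{ bad}\big)^m\le\mathbb P\big((x_j,y)\text{ bad for all }j\big)=o(1).$$
So whp $(1,2)$ is not bad.

On this event write $M=M(1,2)$. For $Y\in\mathfrak g$, the polynomial $\det(I+sM^{-1}Y)$ has no zero with $|s|\,\|Y\|<\eta$. Hence $|\operatorname{tr}M^{-1}Y|\le C\|Y\|/\eta$. Since $M^{-1}\in\mathfrak g$, nondegeneracy of the trace form gives $\|M^{-1}\|\le C/\eta$.

The exchange is an involution that changes probabilities by a bounded factor. By (7.3), also $\|M\|\le C/\eta$ whp. ∎

**Lemma 7.2.** *There is $C_2$ such that whp $\max_y|v_{1,c}(y)-v_{2,c}(y)|\le n^{C_2}|c|$ for all $c$.*

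*Proof.* Take a normalized basis $(w_l)$ of the span of these differences, and write $v_{1,c}-v_{2,c}=\sum_l\mathsf T_{cl}w_l$. In Case A do the same for the dual. Then $\Lambda(V_1(y)-V_2(y))=\Lambda'W(y)$ for a linear map $\Lambda'$ that does not depend on $y$.

By Lemma 7.1, conjugation invariance and (7.2), whp $\Lambda'W(y)$ is within $2n^{C_1}$ of $g(1,1)-g(2,2)$ for all but $o(n)$ vertices $y$. If a coordinate of $\Lambda'$ had norm at least $n^{C_1+1}$, these $W(y)$ would lie within $2/n$ of an affine hyperplane. So Proposition 6.1 gives $\|\Lambda'\|=O(n^{C_1+1})$ whp.

The restriction of $\Lambda'$ to the copies of $S$ is $\Lambda\circ(I\otimes\mathsf T)$. It depends linearly on $\mathsf T$, so it suffices to show that it is nonzero when $\mathsf T\ne0$.

If $\mathsf T\ne0$, there is a nonzero $\ell\in E^*$ such that the image of $I\otimes\mathsf T$ contains $(\ell(c)w)_c$ for every $w\in S$. In Case A the restriction therefore takes all values $e\otimes\ell$ with $e\in E$. In Case B it takes all values $e\otimes\ell-(e\otimes\ell)^\dagger$. There $\dim E\ge2$, since $\mathfrak g\neq0$, and the range of $(e\otimes\ell)^\dagger$ lies in $\mathbb C\beta_1^{-1}\ell$. Any $e$ outside this line gives a nonzero value. ∎

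### 7.3 From typical columns to the norm

Lemma 7.2 applies to every generator $i$ with $E_i\ne0$. Call the edge $(x,i)$ *tame* if the block columns of $\delta^{-1}$ indexed by $(x,i)$ and $(1,i)$ differ by at most $n^{C_2}$ in each entry. After enlarging $C_2$, conjugation invariance and Markov's inequality show that whp all but $o(n)$ edges are tame. Work on this event, and on the event of Lemma 4.1 for $\mathcal S^\vee$ with $m=0$.

Take any row $\rho$ of $\delta^{-1}$, associated with a vertex $x_0$ and a unit functional $\phi$ on $S$. It assigns $\rho(e)\in E_i^*$ to each edge of type $i$, and
$$\sum_h\operatorname{sgn}(h)\,\rho(e(x,h))\circ p_h=\phi\,1_{x=x_0}.$$
Use this equation at a vertex $x\ne x_0$ whose edges are all tame. It gives
$$\sum_i\rho(1,i)\circ(p_i-p_{-i})=O(n^{C_2}).$$
Since $\delta(1)$ is invertible, $\rho(1,i)=O(n^{C_2})$. So $\rho=O(n^{C_2})$ on all tame edges.

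Let $u(x)$ be the orthogonal projection of $(\rho(e(x,h)))_h$ onto $S^\vee$. The projection changes this vector only at $x_0$, and there by $O(1)$. So $|\delta^\vee u|=O(1)$ everywhere, and $N_u(t_0)=o(n)$ for $t_0=Cn^{C_2}$.

Lemma 4.1 gives $N_u(L^jt_0)\le(1+\varepsilon)^{-j}n$, which is less than $1$ for some $j=O(\log n)$. Thus $\max|u|\le n^{C_3}$, uniformly over all rows. This proves the first assertion of Theorem 2. ∎

## 8. Determinants and eigenvalues

Let $b$ be admissible. Let $\nu_n$ and $\nu$ be the spectral distributions of $b(P)^*b(P)$ and $b(\lambda)^*b(\lambda)$. The graph of $\sigma$ has a bounded expected number of cycles of each fixed length. So the moments converge, and $\nu_n\to\nu$ weakly in probability.

We must show that $\int\log t\,d\nu_n\to\int\log t\,d\nu$. If the limit is $-\infty$, this follows from weak convergence. Assume it is finite.

Put $f_\eta(t)=\log\max(t,\eta)$, which has Lipschitz constant $1/\eta$. For uniform tuples, apply Jackson's approximation theorem with degree $q=\lceil n^{1/5}\rceil$, and then (B). Uniformly for $n^{-1/10}\le\eta\le1$, this gives
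$$\mathbb E\int f_\eta\,d\nu_n-\int f_\eta\,d\nu=O(n^{-1/10}).\tag{8.1}$$
The coupling of Section 2 changes $b(P)^*b(P)$ by a matrix of expected rank $O(\log n)$. By interlacing, it changes the expectation by $O(n^{-1}\log^2n)$. So (8.1) holds for every $\theta$.

Take $\eta=n^{-1/10}$. Whp $\nu_n$ is supported on $t\ge n^{-2C}$, and there
$$0\le f_\eta(t)-\log t\le40C\big(f_{\sqrt\eta}(t)-f_\eta(t)\big).$$
By (8.1) and the integrability of $\log t$ under $\nu$, the expected $\nu_n$-integral of the right side tends to zero.

For fixed $\epsilon\in(0,1)$, (8.1) also gives
$$\mathbb E\int(f_\epsilon-f_\eta)\,d\nu_n\to\int(f_\epsilon-\log)\,d\nu .$$
The integrand is nonnegative for large $n$, and the limit tends to $0$ with $\epsilon$. Finally, $\int f_\epsilon\,d\nu_n\to\int f_\epsilon\,d\nu$ in probability. Together these statements give $\int\log t\,d\nu_n\to\int\log t\,d\nu$ in probability. This completes the proof of Theorem 2. ∎

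**Proof of Theorem 1.** For almost every $z$, Theorem 2 gives
$$\frac1{kn}\log|\det(a(P)-z)|\to\log\Delta(a-z)\quad\text{in probability.}$$
Both sides are logarithmic potentials of probability measures on a fixed disc. They are therefore uniformly bounded in $L^2_{\rm loc}(\mathbb C)$, and the convergence holds in $L^1_{\rm loc}(\mathbb C)$ in probability. Taking distributional Laplacians proves the theorem. ∎
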